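# There may be no ultrafilter with property (s)

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is consistent with ZFC, with the continuum arbitrarily large, that no nonprincipal ultrafilter on $\omega$ has Marczewski's property (s). In this model, every extension that adds a real destroys every nonprincipal ultrafilter on $\omega$. This answers both existence questions in Miller's *Ultrafilters with property (s)*. In the same model there is no $\mathcal I$-ultrafilter for any $F_{\sigma\delta}$ ideal $\mathcal I$, including the density zero ideal.

## 1. Introduction

Ultrafilters are nonprincipal and on $\omega$. An ultrafilter $U\subseteq 2^\omega$ has *property (s)* if every perfect set has a perfect subset contained in $U$ or disjoint from $U$. For a proper ideal $\mathcal I$ on $\omega$ containing the finite sets, $U$ is an *$\mathcal I$-ultrafilter* if for every $f:\omega\to\omega$ there is $A\in\mathcal I$ with $f^{-1}(A)\in U$. The density zero ideal is denoted $\mathcal Z$.

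Steprāns asked whether an ultrafilter can have property (s). Miller [M] proved that $U$ generates an ultrafilter in some extension with a new real if and only if it does so in a Sacks extension. Such a *Sacks-indestructible* ultrafilter has property (s), and P-points are examples. Miller asked:

1. Does ZFC prove that some ultrafilter has property (s)?
2. Does ZFC prove that some ultrafilter is Sacks-indestructible?

**Previous results.** Chodounský, Guzmán and Hrušák [CGH] studied the second question and left it open. They proved that every Sacks-indestructible ultrafilter is a $\mathcal Z$-ultrafilter. Each of the following was known to be consistent:

- There are no P-points (Shelah, see [W]; see also [CG, CGV]).
- There are no nowhere dense ultrafilters (Shelah [Sh]).
- There is no $\mathcal I$-ultrafilter for any $F_\sigma$ ideal $\mathcal I$ (Cancino-Manríquez [C]).
- Every ultrafilter is Tukey top and none is nowhere dense, with the continuum arbitrarily large (Cancino-Manríquez and Zapletal [CZ]).

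In the other direction, Guzmán and Hrušák [GH] found an $F_{\sigma\delta\sigma}$ ideal $\mathcal I$ such that, in ZFC, every filter of character less than $\mathfrak c$ extends to an $\mathcal I$-ultrafilter. They showed that this extension property can fail for all $F_{\sigma\delta}$ ideals.

**New results.**

**Theorem A.** Assume CH and $2^{\aleph_1}=\aleph_2$, and let $\kappa=\kappa^{\aleph_0}\ge\aleph_2$. There is a proper $\aleph_2$-c.c. forcing $\mathbb P$ with the Sacks property that forces $\mathfrak c=\kappa$ and the following statement:

> For every ultrafilter $U$ and every ground-model proper filter $\mathcal H$ on $\omega$, there is $f:\omega\to\omega$ such that $f^{-1}(H)\in U$ for all $H\in\mathcal H$.

**Theorem B.** The following hold in the extension by $\mathbb P$.

1. No ultrafilter has property (s).
2. No ultrafilter generates an ultrafilter in any further extension with a new real.
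3. There is no $\mathcal I$-ultrafilter for any $F_{\sigma\delta}$ ideal $\mathcal I$. In particular there is no $\mathcal Z$-ultrafilter.

Both of Miller's questions therefore have negative answers. By [GH], part 3 cannot be extended to $F_{\sigma\delta\sigma}$ ideals. Part 3 also implies all four statements listed above. For the Tukey statement, use Guzmán's theorem that an ultrafilter which is not a $\mathcal Z$-ultrafilter is Tukey top [CZ, §2].

**Method.** We add functions $f_\xi$, for $\xi<\omega_2$. Given $H\in\mathcal H$, two isomorphic conditions about $f_\xi$ and $f_\zeta$ can be amalgamated to force $f_\xi^{-1}(H)\cup f_\zeta^{-1}(H)\in U$. The new device that permits this is the notion of a pattern in §2.

The use of partitions into small classes comes from [Sh]. The plan of reaching all ultrafilters through $\aleph_2$ auxiliary reals and a restricted product over filters comes from [CZ]. The covering lemma in §6 is in the spirit of the Covering Property Axiom [CP].

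We work in a ground model $V$ satisfying the hypotheses of Theorem A. Borel sets and functions are reinterpreted in extensions by their codes.

## 2. Patterns

Fix a proper filter $\mathcal H$ on $\omega$. An *$\mathcal H$-pattern* is a nonempty countable set $T\subseteq\omega^s$, with countable *support* $s\subseteq\omega_2$, such that
$$\{u(\gamma):u\in T,\ u{\restriction}\gamma=t{\restriction}\gamma\}\in\mathcal H\qquad(t\in T,\ \gamma\in s).\tag{1}$$

Write $T'\le T$ if $s'\supseteq s$, $T'{\restriction}s=T$, and there is a *section* $\sigma:T\to T'$. This means that $\sigma(t)\supseteq t$ and
$$t{\restriction}\gamma=u{\restriction}\gamma\ \Longrightarrow\ \sigma(t){\restriction}\gamma=\sigma(u){\restriction}\gamma\qquad(t,u\in T,\ \gamma\in s).$$
Sections compose, so $\le$ is transitive.

**Lemma 1.**

(a) Every pattern has an extension whose support contains a given $\gamma<\omega_2$.

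(b) Let $T^0\ge T^1\ge\cdots$ have sections $\sigma^n:T^n\to T^{n+1}$. For $t\in T^n$ put
$$\sigma^{n\omega}(t)=t\cup\sigma^n(t)\cup\sigma^{n+1}\sigma^n(t)\cup\cdots.$$
Then $T^\omega=\bigcup_n\sigma^{n\omega}[T^n]$ is a pattern below every $T^n$.

(c) Let $T,T'$ have distinct supports $s,s'$. Put $R=s\cap s'$ and suppose that $R<s\setminus R<s'\setminus R$. Suppose that an order isomorphism $s\to s'$ carries $T$ to $T'$. Let $\gamma=\min(s\setminus R)$, $\gamma'=\min(s'\setminus R)$ and $H\in\mathcal H$. Then
$$T''=\{t\cup t':t\in T,\ t'\in T',\ t{\restriction}R=t'{\restriction}R,\ \text{and }(t(\gamma)\in H\text{ or }t'(\gamma')\in H)\}$$
is a pattern below both $T$ and $T'$.

*Proof.* (a) If $\gamma$ is new, allow all values at $\gamma$ and let the section assign the value $0$.

(b) We have $T^\omega{\restriction}s^n=T^n$, and each $\sigma^{n\omega}$ is a section. Given a member of $T^\omega$ and a coordinate $\gamma$, write that member as $\sigma^{n\omega}(t)$ with $n$ so large that $\gamma\in s^n$. Its set (1) contains the set (1) for $t$ in $T^n$.

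(c) For $y\in T{\restriction}R$, use (1) to choose $a(y)\in T$ extending $y$ with $a(y)(\gamma)\in H$. Let $a'(y)\in T'$ be its copy. The maps
$$t\mapsto t\cup a'(t{\restriction}R),\qquad t'\mapsto a(t'{\restriction}R)\cup t'$$
are sections.

Consider the set (1) for $t\cup t'\in T''$ at a coordinate $\delta$. If $\delta\in s$, it equals the corresponding set in $T$. If $\delta=\gamma'$, it contains the intersection of $H$ with the corresponding set in $T'$. If $\delta>\gamma'$, it equals the corresponding set in $T'$. ∎

An *exhaustion* of $T$ is a sequence $F_1\subseteq F_2\subseteq\cdots$ of nonempty finite sets with union $T$.

## 3. The forcing

### Indices

Let $Y=2^{\kappa\times\omega}$ and $\Omega=\omega\times Y$. The *rows* of $z\in Y$ are denoted $z_\eta\in2^\omega$. For $E\subseteq\Omega$ put $E_z=\{k:(k,z)\in E\}$.

A subset of $Y$ or $\Omega$ is *measurable* if it depends, in a Borel way, on only countably many rows. Let $\mathcal B_\alpha$ be the $\sigma$-algebra of measurable subsets of $\Omega$ that depend only on rows below $\alpha$. By CH, $|\mathcal B_\alpha|=\aleph_1$ for $\alpha<\omega_2$.

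An ideal $J$ of $\mathcal B_\alpha$, not necessarily proper, is *suitable* if it contains every $\{k\}\times Y$ and satisfies:

> **(J)** If $E_w\in J$, for $w\in2^{<\omega}$, are pairwise disjoint, then for some $\eta<\alpha$ the set
> $$E[\eta]=\bigcup_w\{(k,z)\in E_w:w\subset z_\eta\}$$
> belongs to $J$.

Let $\Lambda$ be the set of triples $i=(\alpha,J,\mathcal H)$, where $\alpha<\omega_2$, $J$ is a suitable ideal of $\mathcal B_\alpha$, and $\mathcal H$ is a proper filter on $\omega$. Then $|\Lambda|=\aleph_2$.

### Boxes

Let $i=(\alpha,J,\mathcal H)\in\Lambda$. An *$i$-box* $c$ consists of the following data.

- An $\mathcal H$-pattern $T$, with support $s$, and an exhaustion $(F_n)$ of $T$.
- A function $\pi:\Omega\to\omega$ whose fibres belong to $J$. The fibre $D=\pi^{-1}(0)$ is the *stem*.
- For each $\gamma\in s$, a $\mathcal B_\alpha$-measurable function $e_\gamma:d_\gamma\to\omega$, where $D\subseteq d_\gamma\in\mathcal B_\alpha$ and $\pi$ is bounded on $d_\gamma$.

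In particular $d_\gamma\in J$. The *trivial box* has $s=\emptyset$ and $\pi(k,z)=k$.

For $z\in Y$, let $[c]_z$ be the set of all $f:s\times\omega\to\omega$ obtained by choosing $t_n\in F_n$ for each $n\ge1$ and setting
$$f(\gamma,k)=\begin{cases}e_\gamma(k,z)&\text{if }(k,z)\in d_\gamma,\\ t_{\pi(k,z)}(\gamma)&\text{otherwise.}\end{cases}$$
This is a nonempty compact set. Call the fibres of $\pi(\cdot,z)$ the *classes at $z$*. The values on the stem are fixed, and the choices on the other classes are independent of one another.

For $i$-boxes $c',c$, write $c'\le_z c$ if:

- **(O1)** $T'\le T$.
- **(O2)** $\pi'(\cdot,z)\le\pi(\cdot,z)$, and $\pi'(\cdot,z)$ is constant on each class of $c$ at $z$.
- **(O3)** Every member of $[c']_z$ restricts to a member of $[c]_z$.

This relation is transitive and depends only on the rows of $z$ below $\alpha$. It is a measurable condition on $z$, since by compactness (O3) can be checked on finite subsets of $s\times\omega$.

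**Lemma 2.** Let $c$ be a box, let $T'\le T$, let $(F'_n)$ be any exhaustion of $T'$, and let $m<\omega$. There is a box $c'$ with pattern $T'$ and exhaustion $(F'_n)$ such that $c'\le_z c$ for all $z$, and
$$\pi'\le\max(\pi-m,0),\qquad d'_\gamma=d_\gamma\cup D'\quad(\gamma\in s).$$

*Proof.* Choose $m<m_1<m_2<\cdots$ with $F'_n{\restriction}s\subseteq F_{m_n}$. Put $\pi'=0$ where $\pi<m_1$, and $\pi'=n$ where $m_n\le\pi<m_{n+1}$. Fix $t\in F_1$. For $\gamma\in s$, extend $e_\gamma$ by the constant $t(\gamma)$ on $D'\setminus d_\gamma$. For new $\gamma$, let $e'_\gamma$ be the zero function on $D'$. ∎

### Conditions

A *head* is a countable partial function $h$ from $\kappa\times\omega$ to $2$ that leaves infinitely many cells undefined in every row. Thus heads are the conditions of the countable support product of Silver forcing. Put $[h]=\{z\in Y:h\subseteq z\}$.

A condition $p\in\mathbb P$ consists of a head $h^p$, a countable set $\Lambda^p\subseteq\Lambda$, and an $i$-box $c_i^p$ for each $i\in\Lambda^p$. Put $q\le p$ if $h^q\supseteq h^p$, $\Lambda^q\supseteq\Lambda^p$, and
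$$c_i^q\le_z c_i^p\qquad(i\in\Lambda^p,\ z\in[h^q]).$$
Write $q\le^\circ p$ if, in addition, the last requirement holds for all $z\in Y$.

**Lemma 3.** If $q\le p$, there is $r\le q$ with $r\le^\circ p$.

*Proof.* Let $i=(\alpha,J,\mathcal H)\in\Lambda^p$. Lemma 2 gives a box $c$, with the same pattern and exhaustion as $c_i^q$, such that $c\le_z c_i^p$ for all $z$. Define $c_i^r$ using the data of $c_i^q$ when $z\supseteq h^q{\restriction}(\alpha\times\omega)$, and the data of $c$ for other $z$. Leave the rest of $q$ unchanged. ∎

Let $G$ be generic. By density, $\bar z=\bigcup_{p\in G}h^p$ is total and has pairwise distinct rows. By Lemmas 1(a) and 2, for each $i$ and $\gamma$ it is dense to have $\gamma$ in the support of the $i$-box.

Fix $i$. By $\mathbf\Pi^1_1$-absoluteness, the sets $[c_i^p]_{\bar z}$, for $p\in G$ with $i\in\Lambda^p$, form an inverse system of nonempty compact spaces under restriction. Hence there is $f^i:\omega_2\times\omega\to\omega$ that restricts into all of them. Fix a name for such a function, and write $f^i_\gamma=f^i(\gamma,\cdot)$.

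## 4. Amalgamation

Let $S^2_1$ be the set of ordinals below $\omega_2$ of cofinality $\omega_1$.

**Lemma 4.** The forcing $\mathbb P$ is $\aleph_2$-c.c. Moreover, fix $i=(\alpha,J,\mathcal H)\in\Lambda$. For each $\xi\in S^2_1$, let $H_\xi\in\mathcal H$, and let $p_\xi$ be a condition whose $i$-box has $\xi$ in its support. Then there are $\xi<\zeta$, $E\in J$ and $q\le p_\xi,p_\zeta$ such that
$$q\Vdash\ \omega=E_{\bar z}\cup(f^i_\xi)^{-1}(H_\xi)\cup(f^i_\zeta)^{-1}(H_\zeta).$$

*Proof.* Start with any conditions $p_\xi$, for $\xi\in S^2_1$. Let $s_\xi$ be the union of the supports of the patterns in $p_\xi$. By Fodor's lemma, CH and the $\Delta$-system lemma, pass to $\aleph_2$ indices such that:

- $s_\xi\cap\xi$ is a fixed set $R$, and $s_\xi\subseteq\zeta$ whenever $\xi<\zeta$;
- the sets of rows used by the heads form a $\Delta$-system, and the heads are identical on its root;
- the sets $\Lambda^{p_\xi}$ form a $\Delta$-system with root $\Lambda_0$.

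For each $j\in\Lambda_0$ there are only $\aleph_1$ many $j$-boxes up to order isomorphism of the support. So there are $\xi<\zeta$ such that, for all $j\in\Lambda_0$, the boxes $c=c_j^{p_\xi}$ and $c'=c_j^{p_\zeta}$ are copies of each other and their supports have the same intersection with $R$. In particular they have the same function $\pi$. For the second assertion, also arrange $H_\xi=H_\zeta$.

We amalgamate each such pair. If the supports are equal, then $c=c'$. Otherwise take $T''$ from Lemma 1(c). Use $H=H_\xi$ for the index $i$ of the second assertion, and $H=\omega$ in all other cases.

Fix an exhaustion of $T''$. Apply the construction of Lemma 2 to $c$ and to $c'$, using the same numbers $m_n$ and corresponding elements $t,t'$. The two results have the same function $\pi''$ and the same $e_\delta$ for $\delta\in s\cap s'$. Take $e_\delta$ from the first for $\delta\in s$ and from the second for $\delta\in s'$. This gives a box $c''$ below both $c$ and $c'$ at every $z$.

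These boxes, the boxes outside $\Lambda_0$, and the union of the two heads form a common extension $q$.

In the second assertion, $\xi$ and $\zeta$ are the coordinates $\gamma,\gamma'$ of Lemma 1(c). Put $E=d''_\xi\cup d''_\zeta$. If $k\notin E_{\bar z}$, then $f^i_\xi(k)$ and $f^i_\zeta(k)$ are read from a single member of $T''$. So one of them lies in $H_\xi$. ∎

**Proposition 5.** The displayed statement of Theorem A holds in $V[G]$.

*Proof.* Let $\dot U$ be forced by every condition to be an ultrafilter. For $\alpha\le\omega_2$ let
$$J_\alpha=\{E\in\mathcal B_\alpha:\ \Vdash E_{\bar z}\notin\dot U\}.$$
This is an ideal containing every $\{k\}\times Y$.

Let $(E_w)$ be a pairwise disjoint family in $J_{\omega_2}$. If $\eta\ne\eta'$, then $\bar z_\eta\ne\bar z_{\eta'}$, so $E[\eta]_{\bar z}\cap E[\eta']_{\bar z}$ is a finite union of sets $(E_w)_{\bar z}$. It is therefore forced that $E[\eta]_{\bar z}\in\dot U$ for at most one $\eta$. By the $\aleph_2$-c.c., $E[\eta]\in J_{\omega_2}$ for some $\eta<\omega_2$.

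Each $J_\beta$ with $\beta<\omega_2$ has at most $\aleph_1$ such families. Closing under witnesses $\eta$, we obtain $\alpha\in S^2_1$ for which $J_\alpha$ is suitable.

Given $\mathcal H\in V$, put $i=(\alpha,J_\alpha,\mathcal H)$. Suppose that some $p$ forces that no $f^i_\xi$ is as required. For each $\xi\in S^2_1$, choose $H_\xi\in\mathcal H$ and $p_\xi\le p$ such that
$$p_\xi\Vdash(f^i_\xi)^{-1}(H_\xi)\notin\dot U$$
and $\xi$ is in the support of the $i$-box of $p_\xi$. Lemma 4 gives a condition forcing that $\omega$ is the union of three sets outside $\dot U$. This is a contradiction. ∎

## 5. Fusion

**Lemma 6.** If finitely many measurable sets cover $[h]$, then one of them contains $[h']$ for some head $h'\supseteq h$.

*Proof.* Restrict to the countably many relevant rows, and identify $[h]$ with the Cantor space on their undefined cells. One of the sets is comeager in the basic open set given by some finite function $u$.

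By the usual characterization of comeager sets [B, Theorem 5.2], there are finite functions $u_n$, whose domains are disjoint from one another and from $\operatorname{dom}u$, such that this set contains every point extending $u$ and infinitely many $u_n$. Add to $h$ the function $u$ and an infinite subsequence of the $u_n$, sparse enough to leave infinitely many cells undefined in each row. ∎

A *variant* of $p$ is a condition $v$ obtained by changing values of $h^p$ and changing values of the functions $e_{i,\gamma}^p$ on the stems $D_i^p$. All domains and all other data stay the same.

For $r\le^\circ p$, define $r*v$ by overwriting $h^r$ with $h^v$ on $\operatorname{dom}h^p$, and $e^r_{i,\gamma}$ with $e^v_{i,\gamma}$ on $D_i^p$, for $i\in\Lambda^p$ and $\gamma\in s_i^p$. The overwritten positions have fixed values in $p$ and in all its $\le^\circ$-extensions. Consequently $r\mapsto r*v$ is a $\le^\circ$-isomorphism from $\{r:r\le^\circ p\}$ onto $\{r:r\le^\circ v\}$.

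Fix a large regular $\theta$. By a *model* we mean a countable $N\prec H(\theta)$ containing $\kappa$, and hence $\mathbb P$. Treating variants one at a time and applying Lemma 3 inside $N$ gives:

> **(V)** Suppose that $p$ and finitely many variants of $p$ belong to $N$, and that $O$ is dense open in the poset $\mathbb P\cap N$. Then there is $r\le^\circ p$ in $N$ such that $r*v\in O$ for each of these variants $v$.

Here $O$ need not belong to $N$.

Split $\{1,2,\dots\}$ into consecutive intervals $L_0,L_1,\dots$ with $|L_j|=2^{j^2}$. Label the elements $n\in L_j$ bijectively by the $j$-tuples $(w_{n,l})_{l<j}$ of binary strings of length $j$. Put
$$b(j)=\sum_{n\in L_j}2^n(n+1)^{n^2}.$$

**Proposition 7.** Let $N$ be a model, let $p\in\mathbb P\cap N$, and let $O_j$, for $j<\omega$, be dense open in $\mathbb P\cap N$. There are $W_j\subseteq O_j$ with $|W_j|\le b(j)$, and $q\le p$, such that every $W_j$ is predense below $q$.

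The $W_j$ can be chosen so that, for every isomorphism $\iota:(N,\in,\kappa)\to(N',\in,\kappa)$ onto a model, there is also an extension of $\iota(p)$ below which every $\iota[W_j]$ is predense.

*Proof.* **Step 1: a decreasing sequence.** We choose conditions in $N$,
$$p=p_0=r_0\ge^\circ p_1\ge^\circ r_1\ge^\circ p_2\ge^\circ\cdots.$$
A superscript $n$ denotes data of $p_n$. For $i\in\Lambda^{p_n}$, fix a section $\sigma_i^n:T_i^n\to T_i^{n+1}$ in $N$, and define the *block*
$$B_i^n=D_i^{n+1}\setminus D_i^n.$$

During the construction, list without repetition all indices that appear as $i_0,i_1,\dots$, so that $i_l\in\Lambda^{p_n}$ for $n=\min L_{l+1}$. Add trivial boxes if more indices are needed. Call $i_l$ *active at $n$* if $n\ge\min L_{l+1}$.

In passing from $r_{n-1}$ to $p_n$, arrange the following.

- **(F1)** A cell $a_n\in\operatorname{dom}h^{p_n}\setminus\operatorname{dom}h^{r_{n-1}}$ is chosen. Every row used in the construction contains infinitely many $a_n$.
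- **(F2)** $\pi_i^n\le\max(\pi_i^{n-1}-1,0)$ for all $i\in\Lambda^{p_{n-1}}$.
- **(F3)** If $i$ is active at $n$, the first set $S_i^n$ in the exhaustion of $T_i^n$ has at most $n$ elements. At consecutive active stages, $\sigma_i^{n-1}[S_i^{n-1}]\subseteq S_i^n$. Every member of every $T_i^m$ is eventually carried into some $S_i^n$ by the sections.
- **(F4)** For every pair $(i,\gamma)$ that appears, $d_{i,\gamma}^n=D_i^n$ for all sufficiently large $n$.

Lemma 2 and bookkeeping achieve this. For (F3), that lemma lets us prescribe the exhaustion, and we add one requested element at each stage. For (F4), take $m$ in Lemma 2 above the bounds of $\pi$ on the finitely many sets $d_\gamma$ listed so far.

Given $p_n$, let $\mathcal V_n$ consist of the variants of $p_n$ obtained as follows. Assign arbitrary bits to $a_1,\dots,a_n$. Then, for each $m<n$ and each $i$ active at $m$, do one of two things:

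- leave the block $B_i^m$ unchanged; or
- choose $t\in S_i^m$ and, for every $\gamma\in s_i^m$, reset $e_{i,\gamma}$ to $t(\gamma)$ on $B_i^m\setminus d_{i,\gamma}^m$.

Then $\mathcal V_n\subseteq N$ and $|\mathcal V_n|\le2^n(n+1)^{n^2}$. For $n\in L_j$, use (V) to choose $r_n$ with $r_n*v\in O_j$ for all $v\in\mathcal V_n$. Put
$$W_j=\{r_n*v:n\in L_j,\ v\in\mathcal V_n\}.$$

**Step 2: the limit.** Let $h^q$ be $\bigcup_nh^{p_n}$ with all the cells $a_n$ removed from its domain. By (F1), it is a head extending $h^p$. Let $\Lambda^q=\bigcup_n\Lambda^{p_n}$.

Fix $i=i_l=(\alpha,J,\mathcal H)$ and suppress the subscript $i$. Let $n_0$ be its first active stage. We define its box $c$ in $q$.

The pattern is $T^\omega$ from Lemma 1(b). Put $F_n=\sigma^{n\omega}[S^n]$ for $n\ge n_0$, and $F_n=F_{n_0}$ for $1\le n<n_0$. By (F3), this is an exhaustion.

By (F2), the set $D^{n_0}$ and the blocks $B^n$, for $n\ge n_0$, partition $\Omega$. By (O3), the functions $e_\gamma^n$ cohere to a total $\mathcal B_\alpha$-measurable function $g_\gamma$.

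For a binary string $w$ of length $j>l$, put
$$E_w=\bigcup\{B^n:n\in L_j,\ w_{n,l}=w\}.$$
Put $E_w=\emptyset$ for shorter $w$. These are disjoint members of $J$, so (J) gives $\eta_l<\alpha$ with $E[\eta_l]\in J$. With $n$ ranging over stages $n\ge n_0$, define
$$D=D^{n_0}\cup E[\eta_l],\qquad \pi=0\text{ on }D,\qquad \pi=n\text{ on }B^n\setminus D,$$
$$d_\gamma=D\cup\bigcup_{n:\,\gamma\notin s^n}B^n\cup\bigcup_{n:\,\gamma\in s^n}(B^n\cap d_\gamma^n),\qquad e_\gamma=g_\gamma{\restriction}d_\gamma.$$
By (F4), $\pi$ is bounded on $d_\gamma$. So $c$ is a box.

For $n\ge n_0$, the set $B^n_z$ is contained in $D_z$ if $w_{n,l}\subset z_{\eta_l}$, and is disjoint from $D_z$ otherwise. Blocks before $n_0$ are contained in $D$.

For every $n$ with $i\in\Lambda^{p_n}$ and every $z$, we claim:

- **(a)** $\pi\le\pi^n+n$.
- **(b)** $\pi(\cdot,z)$ is constant on each class of $c^n$ at $z$ other than the stem.
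- **(c)** Every $f\in[c]_z$ agrees on $s^n\times(\omega\setminus D^n_z)$ with a member of $[c^n]_z$.

For (a), we have $\pi\le n$ on $D^n$. On $B^m$ with $m\ge n$, we have $\pi\le m$, while (F2) gives $\pi^n\ge m-n+1$.

For (b), each $B^m_z$ with $m\ge n$ is a union of classes of $c^n$ by (O2), and $\pi(\cdot,z)$ is constant on it.

For (c), consider $f$ on $s^m\times B_z^m$, where $m\ge n$. If $B_z^m\subseteq D_z$, then $f$ is given there by the $g_\gamma$, as is every member of $[c^{m+1}]_z$. Otherwise $f$ agrees there with the member of $[c^m]_z$ that uses one fixed $t\in S^m$ on all classes. In either case, $f$ agrees on $s^n\times B_z^m$ with a member of $[c^n]_z$. These members can be glued together, because the blocks are disjoint unions of classes of $c^n$.

Apply (a)–(c) with $n=0$. Since $D^0\subseteq D$ and $e_\gamma=e^0_\gamma$ on $D^0$, we get $q\le^\circ p$.

**Step 3: predensity.** Fix $j$ and $q'\le q$, and put $n^*=\max L_j+1$. We extend $q'$ several times, keeping its name. By Lemma 2, arrange
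$$\pi_i^{q'}\le\max(\pi_i^q-n^*,0)\quad\text{on }\omega\times[h^{q'}]\qquad(i\in\Lambda^q).\tag{2}$$

Extend the head to decide $z_{\eta_l}{\restriction}j$ for all $l<j$. Let $n\in L_j$ have the resulting tuple as its label. Then
$$(B_i^n)_z\subseteq(D_i^q)_z\qquad(i\in\Lambda^{p_n},\ z\in[h^{q'}]).\tag{3}$$
For active indices this follows from the choice of $n$. For the others it holds because their first active stage is later than $n$.

Let $z\in[h^{q'}]$. By (2) and (a), $(D_i^{n+1})_z$ lies in the stem of $c_i^{q'}$ at $z$, so $q'$ fixes the values there. These values come from a member of $[c_i^q]_z$. By the definition of $q$, their restrictions to the sets $s_i^n\times(D_i^n)_z$ are the values prescribed by some $v\in\mathcal V_n$. We can choose the bits of $v$ so that $h^v\subseteq z$.

For each $v$, the set of $z$ for which $v$ works is measurable. By Lemma 6, extend the head so that a single $v$ works for all $z\in[h^{q'}]$.

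Now let $i\in\Lambda^{p_{n+1}}$ and $z\in[h^{q'}]$. We check that $c_i^{q'}$ is $\le_z$ the $i$-box of $p_{n+1}*v$.

- (O1) follows from Lemma 1(b).
- (O2) follows from (2), together with (a) and (b) at $n+1$.
- Off $(D_i^{n+1})_z$, (O3) follows from (c). On $s_i^n\times(D_i^n)_z$, it follows from the choice of $v$. On the rest of $s_i^{n+1}\times(D_i^{n+1})_z$, both boxes prescribe the values $g_\gamma$, by (3) and the definition of $d_\gamma$. If $i\notin\Lambda^{p_n}$, they both do so on this entire set, since $D_i^{n+1}\subseteq D_i^q$.

Since $p_{n+1}*v\le^\circ r_n*v$, the boxes of $q'$ extend those of $r_n*v$ on $[h^{q'}]$. Also, $\operatorname{dom}h^{r_n}$ contains no $a_m$ with $m>n$, and $h^{q'}\supseteq h^q\cup h^v$. So $h^{q'}$ extends the head of $r_n*v$. Thus $q'\le r_n*v\in W_j$.

**Step 4: isomorphisms.** Countable sets belonging to a model are subsets of it. Hence applying $\iota$ to each term of the construction gives a $\le^\circ$-decreasing sequence satisfying (F1)–(F4), with variant sets $\iota[\mathcal V_n]$. Steps 2 and 3 use only these properties, so they apply to the image sequence. ∎

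**Proof of Theorem A.** Taking the $O_j$ to be the traces of the dense open sets in $N$ shows that $\mathbb P$ is proper. Taking $O_j$ to decide the $j$th value of a name for a member of $\omega^\omega$ gives a ground-model slalom of the fixed width $b$. This is the Sacks property. In particular, $\mathbb P$ is $\omega^\omega$-bounding.

Together with Lemma 4, properness shows that all cardinals are preserved. We have $|\mathbb P|=\kappa$, and each real in the extension has a name built from countably many conditions. So $\mathfrak c\le\kappa$. The rows of $\bar z$ give equality. Proposition 5 supplies the remaining assertion. ∎

## 6. A covering lemma

To apply Theorem A, we build ground-model filters by recursions of length $\omega_1$. The next lemma lets such a recursion deal with every real of $V[G]$.

For a function $\Theta$ into $\omega^\omega$, call a set $K$ *$\Theta$-thin* if
$$|\{\Theta(x)(j):x\in K\}|\le b(j)\quad\text{for all }j.$$

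**Lemma 8.** Let $X\subseteq2^\omega$ be a nonempty Borel set in $V$. In $V$ there are compact sets $X_\xi\subseteq X$, for $\xi<\omega_1$, and an assignment of a $\Theta$-thin compact set $K(\xi,\Theta)\subseteq X_\xi$ to each Borel $\Theta:X_\xi\to\omega^\omega$, with the following property. For every sequence $(\Theta_\xi)_{\xi<\omega_1}\in V$ of such functions,
$$V[G]\models X=\bigcup_{\xi<\omega_1}K(\xi,\Theta_\xi).$$

*Proof.* Consider tuples $(N,p,\dot x,C)$, where $N$ is a model, $p,\dot x\in N$, $C\subseteq X$ is compact, and $p\Vdash\dot x\in C$. Two tuples have the same *type* if they have the same $C$ and their structures $(N,\in,\kappa,p,\dot x)$ are isomorphic. By CH, we can list all types in a sequence of length $\omega_1$. Fix a representative of the $\xi$th type, and put $X_\xi=C$.

Let $Z$ be the Polish space of $N$-generic filters on $\mathbb P\cap N$ that contain $p$. The clopen sets $Z_r=\{F\in Z:r\in F\}$ form a base. Evaluating $\dot x$ gives a continuous map $\varphi:Z\to C$.

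Given $\Theta$, the Borel map $\Theta\circ\varphi$ is continuous on some $Z^*=\bigcap_jZ^j$, where each $Z^j$ is dense open. Fix a complete compatible metric on $Z^*$. Enumerate the dense open subsets of $\mathbb P$ that belong to $N$. Let $O_j$ consist of those $r\in\mathbb P\cap N$ such that:

- $r$ belongs to the $j$th of these dense open sets;
- $Z_r\subseteq Z^j$;
- $Z_r\cap Z^*$ has diameter at most $2^{-j}$, and $\Theta(\varphi(\cdot))(j)$ is constant on it.

Each $O_j$ is dense open in $\mathbb P\cap N$. Take $W_j$ from Proposition 7. The set
$$Z^{**}=Z^*\cap\bigcap_j\bigcup_{r\in W_j}Z_r$$
is closed and totally bounded in $Z^*$, so it is compact. Put $K(\xi,\Theta)=\varphi[Z^{**}]$. This set is $\Theta$-thin.

Now fix $(\Theta_\xi)\in V$ and suppose $p'\Vdash\dot x'\in X$. The set $X$ is a continuous image of $\omega^\omega$, and $\mathbb P$ is bounding. So we may extend $p'$ to force $\dot x'$ into a ground-model compact set $C\subseteq X$.

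Choose a model $N'$ containing $p'$ and $\dot x'$. Let $\xi$ be the type of the resulting tuple, and let $\iota:N\to N'$ be the isomorphism from its representative. Use the sets $W_j$ chosen for $\Theta_\xi$. By Proposition 7, some $q'\le p'$ forces $G$ to meet every $\iota[W_j]$. Then $q'$ forces $\iota^{-1}[G\cap N']\in Z^{**}$, and hence $\dot x'\in K(\xi,\Theta_\xi)$. ∎

## 7. No ultrafilter has property (s)

Apply Lemma 8 to the Borel set of perfect subtrees of $2^{<\omega}$. In $V$, we recursively choose sets $K_\xi=K(\xi,\Theta_\xi)$ and continuous maps
$$x_\xi^0,x_\xi^1:K_\xi\to2^\omega$$
such that $x_\xi^\varepsilon(Q)$ is a branch of $Q$. Let $\Gamma_\xi$ be the graph on $2^\omega$ with edges $\{x_\xi^0(Q),x_\xi^1(Q)\}$, for $Q\in K_\xi$. We require:

> **(†)** For distinct pairs $(Q,\varepsilon)$, the points $x_\xi^\varepsilon(Q)$ lie in distinct connected components of $\bigcup_{\eta<\xi}\Gamma_\eta$.

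In particular, each $\Gamma_\xi$ is a compact matching.

**The recursion.** At stage $\xi$, the connectedness relation of the earlier graphs is an increasing union of closed, reflexive, symmetric relations $R_j$ with finite sections. To obtain $R_j$, allow paths of length at most $j$ in the first $j$ graphs of an enumeration.

Choose $0=m_0<m_1<\cdots$ with the following property. Given a list of at most $2b(j+1)$ pairs $(Q_a,w_a)$, where $Q_a\in X_\xi$ and $w_a\in Q_a$ has length $m_j$, there are extensions $w'_a\in Q_a$ of length $m_{j+1}$ such that
$$([w'_a]\times[w'_{a'}])\cap R_j=\emptyset\qquad(a\ne a').\tag{4}$$
For a single list, choose branches one at a time, avoiding finitely many points at each choice. Since $R_j$ is closed, sufficiently long initial segments satisfy (4). Compactness of $X_\xi$ gives one length that works for all lists.

Let $\Theta_\xi(Q)(j)$ code $Q\cap2^{\le m_j}$. There are at most $b(j)$ such finite trees with $Q\in K_\xi$. By recursion on $j$, assign to each of them two nodes of length $m_j$, indexed by $\varepsilon<2$, extending the earlier assignments and satisfying (4) at each step. The unions of these nodes define continuous maps $x_\xi^\varepsilon$. Two distinct pairs $(Q,\varepsilon)$ give distinct entries of the list for all large $j$, so (†) holds.

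**Lemma 9.** Every finite union of the graphs $\Gamma_\xi$ has a continuous proper colouring $2^\omega\to2$.

*Proof.* We add the graphs in increasing order of index. We also prove inductively that distinct components can be separated by an *invariant* clopen set, meaning one that is a union of components. Both assertions hold for the empty graph.

Suppose they hold for $\Gamma$, and that $\Gamma_\xi$ is added next. If a compact set meets each $\Gamma$-component at most once, the traces of the $\Gamma$-invariant clopen sets form an algebra separating its points. By compactness, every relatively clopen subset of it is such a trace.

By (†), this applies to
$$C=\{x_\xi^\varepsilon(Q):Q\in K_\xi,\ \varepsilon<2\},$$
which is homeomorphic to $K_\xi\times2$. Flip the old colouring on a suitable $\Gamma$-invariant clopen set, so that it takes the value $\varepsilon$ at each $x_\xi^\varepsilon(Q)$. The result properly colours $\Gamma\cup\Gamma_\xi$.

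Given two components of $\Gamma\cup\Gamma_\xi$, choose representatives $y,y'$, taking them in $C$ when possible. The compact set $C\cup\{y,y'\}$ meets each $\Gamma$-component at most once. It has a $\Gamma_\xi$-invariant relatively clopen subset separating $y$ from $y'$. Extend this subset to a $\Gamma$-invariant clopen set. The extension is also $\Gamma_\xi$-invariant, since all edges of $\Gamma_\xi$ lie in $C$. ∎

**Proof of Theorem B(1) and B(2).** Let $\mathcal C$ be the countable set of continuous maps $2^\omega\to2$. Let $H_\xi\subseteq\mathcal C$ consist of the proper colourings of $\Gamma_\xi$. By Lemma 9, these sets generate a proper filter in $V$.

Let $U\in V[G]$ be an ultrafilter. Theorem A gives $f:\omega\to\mathcal C$ with $f^{-1}(H_\xi)\in U$ for all $\xi$. Define a continuous map
$$\Phi:2^\omega\to\mathcal P(\omega),\qquad\Phi(x)=\{k:f(k)(x)=1\}.$$

By Lemma 8, every perfect tree $Q\in V[G]$ belongs to some $K_\xi$. By absoluteness, $x_\xi^0(Q)$ and $x_\xi^1(Q)$ are branches of $Q$, and
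$$\Phi(x_\xi^0(Q))\mathbin\triangle\Phi(x_\xi^1(Q))\supseteq f^{-1}(H_\xi)\in U.$$
So exactly one of the two images belongs to $U$. Thus every perfect set meets both $\Phi^{-1}(U)$ and its complement.

It follows that the fibres of $\Phi$, which are closed, are countable. The range of $\Phi$ is therefore an uncountable compact set, and contains a perfect set $P$. If $P'\subseteq P$ is perfect, then $\Phi^{-1}(P')$ is closed and uncountable, so it contains a perfect set. Hence $P'$ meets both $U$ and its complement.

Thus $U$ fails property (s). Part 2 follows from Miller's theorem quoted in §1 [M, Theorem 1]. ∎

## 8. No $\mathcal I$-ultrafilters for $F_{\sigma\delta}$ ideals

We use two published results.

- **Separation** ([So]; see also [LR]). An $F_{\sigma\delta}$ proper ideal containing the finite sets is contained in an $F_\sigma$ set disjoint from its dual filter.
- **Saint Raymond's theorem** ([K, §28.E]). Let $A,B$ be analytic subsets of a product of two Polish spaces. Suppose each section $A_y$ is contained in a $K_\sigma$ set disjoint from $B_y$. Then $A$ is covered by countably many Borel sets that have compact sections and are disjoint from $B$.

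We also use the fact that a Borel set with compact sections has Borel projection [K, §28].

**Proof of Theorem B(3).** Fix a Borel parametrization $(\mathcal I_y)_{y\in2^\omega}$ of the $F_{\sigma\delta}$ subsets of $\mathcal P(\omega)$. The set of $y$ that code proper ideals containing the finite sets is coanalytic.

Let $y^*\in V[G]$ be such a code. Since $\omega_1$ is preserved, $y^*$ belongs to a Borel constituent of this coanalytic set that is coded in $V$. Since $\mathbb P$ is bounding, $y^*$ belongs to a ground-model compact set $\Sigma$ of such codes.

Work in $V$, and apply Lemma 8 to
$$X=\{(y,A):y\in\Sigma,\ A\in\mathcal I_y\}.$$
We recursively choose $K_\xi=K(\xi,\Theta_\xi)$. For $y\in\Sigma$ and finite $u\subseteq\omega_1$, write
$$B_\xi(y)=\bigcup\{A:(y,A)\in K_\xi\},\qquad M_u(y)=\omega\setminus\bigcup_{\xi\in u}B_\xi(y).$$
By compactness, each set $\{y:k\in M_u(y)\}$ is open in $\Sigma$. We maintain
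$$M_u(y)\notin\mathcal I_y\quad\text{for all }y\in\Sigma\text{ and all finite }u.\tag{5}$$

At stage $\xi$, fix a finite $u\subseteq\xi$. Consider the following Borel subsets of $\Sigma\times\mathcal P(\omega)$:
$$\{(y,A):A\subseteq M_u(y),\ A\in\mathcal I_y\},\qquad\{(y,A):M_u(y)\setminus A\in\mathcal I_y\}.$$
By (5), separation applies to the restriction of $\mathcal I_y$ to $M_u(y)$. So each section of the first set is contained in a $K_\sigma$ subset of $\mathcal P(M_u(y))$ that misses the corresponding section of the second. By Saint Raymond's theorem, there are Borel sets $C_{u,m}$, for $m<\omega$, with compact sections $C_{u,m}(y)$, that cover the first set and miss the second.

Enumerate all these pairs $(u,m)$ as $(u_j,m_j)$, for $j<\omega$. Let $\rho_j(y)$ be the least $l$ such that, for all $A_1,\dots,A_{b(j)}\in(X_\xi)_y\cup\{\emptyset\}$, the finite set
$$l\cap\bigl(M_{u_j}(y)\setminus(A_1\cup\dots\cup A_{b(j)})\bigr)$$
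is contained in no member of $C_{u_j,m_j}(y)$.

Such an $l$ exists. Otherwise compactness would give $A\in C_{u_j,m_j}(y)$ with $M_{u_j}(y)\setminus A\in\mathcal I_y$. The function $\rho_j$ is Borel, since its definition uses only finite initial segments of $M_{u_j}(y)$ and asks which clopen sets meet the relevant compact sections.

Let $\Theta_\xi(y,A)(j)$ code $A\cap\rho_j(y)$. By thinness, $B_\xi(y)\cap\rho_j(y)$ is covered by at most $b(j)$ members of $(X_\xi)_y$. Hence
$$M_{u_j}(y)\setminus B_\xi(y)\notin C_{u_j,m_j}(y).$$
This holds for every $j$, so $M_u(y)\setminus B_\xi(y)\notin\mathcal I_y$ for every finite $u\subseteq\xi$. Thus (5) is preserved, and the recursion is complete.

Let $\mathcal C'$ be the countable set of continuous maps $\Sigma\to\omega$, and put
$$H_\xi=\{g\in\mathcal C':g(y)\notin A\text{ for all }(y,A)\in K_\xi\}.$$
For finite $u$, the open sets $\{y:k\in M_u(y)\}$, for $k<\omega$, cover $\Sigma$ by (5). A finite clopen partition refining this cover gives a member of $\bigcap_{\xi\in u}H_\xi$. So the $H_\xi$ generate a proper filter in $V$.

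Let $U\in V[G]$ be an ultrafilter. Theorem A gives $f:\omega\to\mathcal C'$ with $f^{-1}(H_\xi)\in U$ for every $\xi$. Put $f^*(k)=f(k)(y^*)$.

If $A\in\mathcal I_{y^*}$, then $(y^*,A)\in K_\xi$ for some $\xi$, by Lemma 8. By absoluteness, $(f^*)^{-1}(A)$ is disjoint from $f^{-1}(H_\xi)$, so it is not in $U$. Therefore $f^*$ witnesses that $U$ is not an $\mathcal I_{y^*}$-ultrafilter. ∎
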